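\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Herm}{\mathcal{H}}
\newcommand{\U}{\mathrm{U}}
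\newcommand{\Orth}{\mathrm{O}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\suc}{\mathsf{succ}}
\newcommand{\ind}{\mathsf{ind}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Optimal Congruence Testing in Every Dimension\\ by Partition Refinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides whether two sets of $n$ points in
$\R^d$ are congruent in time $\CO(n\log n)$, for every fixed $d$. It runs on a
real RAM with the four arithmetic operations and comparisons, where this bound
is optimal. The bound was previously known for $d\le 4$, and the best
deterministic bound for general $d$ was $\CO(n^{\lceil d/3\rceil}\log n)$. The
algorithm encodes geometric data as transition systems of linear size whose
behavioural equivalence is the orbit relation of a symmetry group, and minimizes
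these systems by partition refinement. Within the same time it computes a
canonical ordering of the points and generators of their symmetry group. The
congruence test extends to every compact linear group, to affine equivalence,
and to geometric graphs.
\end{abstract}

\section{Introduction}

A congruence test for two finite point sets $A,B\subseteq\R^d$ has to find two
things:
\begin{enumerate}
\item a translation that aligns the two sets, and
\item an orthogonal map that then carries $A$ onto $B$.
\end{enumerate}
The translation is determined by the centroids. The orthogonal map is easy to
find if the sets have a few distinguished points. It is hard to find if they are
symmetric, or nearly so, because then very many points look alike, and the
possible kinds of symmetry multiply as the dimension grows. We show that the
problem can nevertheless be solved within the time needed for sorting, in every
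fixed dimension.

Congruence is the most basic problem of geometric pattern matching. It is studied
in a model with exact real arithmetic, in which $\Omega(n\log n)$ operations are
necessary already on the line, by reduction from set
equality~\cite{Ben83,Atk87}. In the plane, sorting and string matching give a
matching upper bound~\cite{Man76}. In three dimensions, time $\CO(n\log n)$ was
achieved by Sugihara~\cite{Sug84} for polyhedra, and by Atkinson~\cite{Atk87} and
by Alt, Mehlhorn, Wagener and Welzl~\cite{AMWW88} for point sets. The latter
authors obtained $\CO(n^{d-2}\log n)$ for $d\ge3$. Akutsu~\cite{Aku98} lowered
the exponent by random sampling; combined with an idea of Matou\v{s}ek, this
gives a Monte Carlo algorithm with exponent roughly $d/4$. The best deterministic
bound for general $d$ is $\CO(n^{\lceil d/3\rceil}\log n)$, due to Brass and
Knauer~\cite{BK02}. Kim and Rote~\cite{KR16} reached $\CO(n\log n)$ for $d=4$
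through a detailed analysis of four-dimensional geometry, involving Hopf
fibrations and the classification of reflection groups. For rational coordinates
there are also algorithms that are fixed-parameter tractable in
$d$~\cite{EP97,AR16}; the bounds given for them are polynomial, not near-linear,
in the size of the input. The question left by this line of
work~\cite{BK02,KR16} is whether $\CO(n\log n)$ can be attained in every fixed
dimension. To our knowledge it has remained open for all $d\ge5$.

We answer it affirmatively, starting from the view of partition refinement
developed by Wi{\ss}mann, Dorsch, Milius and Schr\"oder~\cite{WDMS20}. They show
that Hopcroft's rule of processing the smaller half~\cite{Hop71} minimizes
coalgebras of many types in quasilinear time, and that composite types can be
handled by inserting intermediate states. To compute an equivalence quickly, it
therefore suffices to present it as behavioural equivalence in a small coalgebra.
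The obvious coalgebra for congruence, whose states are bases chosen from the
point set, is far too large (Example~\ref{ex:polygons}). We replace it with two
coalgebras of linear size. One of them solves the problem when all admissible
maps are diagonal. The other one finds coordinates in which they are.

Several ingredients have earlier sources. Pruning a set to its smallest class,
and connecting close points by a graph of bounded degree, are standard in
congruence testing~\cite{Atk87,Aku98,BK02}; the packing argument behind such
graphs also appears in~\cite{EP97}. The closest earlier work is that of Kim and
Rote, who condense long symmetric cycles of points into single objects and end
with a translation problem on a two-dimensional torus. We follow this outline,
with different constructions for both parts. Refinement of flags was used for
planar graphs by Hopcroft and Tarjan~\cite{HT73}, and the passage from local to
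global symmetry recalls the local criterion of Delone et al.~\cite{DDSG76}. We
use refinement as a black box, and our systems are of a kind that classical
refinement algorithms can also handle. What is new is the two encodings, and a
condensation step that works in all dimensions without any classification of
groups.

\subsection*{Overview of the paper}
Section~\ref{sec:prelim} fixes the machine model and collects the results we cite
on partition refinement and on matrix algebras.

In Section~\ref{sec:abstract} we pass from real to complex space and outline the
algorithm. Over the complex numbers, the only groups that have to be considered
are products of unitary groups.

Section~\ref{sec:torus} treats the group of diagonal unitary matrices. A cyclic
lexicographic successor function turns the points into a strongly connected
automaton whose behavioural equivalence classes are the orbits.

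Section~\ref{sec:halving} contains the main step. It replaces any large set of
non-scalar Hermitian matrices, equivariantly, by such a set of at most half the
size. Either refinement separates two of the matrices, and we keep a smaller
class, or it exhibits a large finite group. In the second case Jordan's theorem
yields a matrix with a short orbit.

Section~\ref{sec:main} assembles the algorithm and proves the main result
(Theorem~\ref{thm:main}). Section~\ref{sec:other} extends it to other groups and
other geometric objects.

\section{Preliminaries}\label{sec:prelim}

\subsection{Computing with Real Numbers}

\begin{assumption}\label{ass:model}
The dimension $d$ is fixed, and the words \emph{constant} and \emph{bounded}, as
well as the $\CO$-notation, allow dependence on $d$. We use a RAM with integer
cells of $\CO(\log n)$ bits and with real cells, on which $+,-,\times,/$ and
comparisons take unit time. There is no rounding operation.
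\end{assumption}

Complex numbers are pairs of reals. We write $\C^\times=\C\setminus\{0\}$ and
$\T=\{z\in\C:|z|=1\}$, and we take $\arg z\in[0,2\pi)$. Arguments are never
computed, but two of them can be compared by a few sign tests. Linear algebra in
bounded dimension takes constant time. A \emph{label} is a tuple of reals of
bounded length. Labels are ordered lexicographically, and finite sets of labels
are compared as sorted lists.

A \emph{root extraction} returns the $i$-th smallest real root of a nonzero real
polynomial of bounded degree. A bounded number of these can be allowed for free.

\begin{lemma}\label{lem:roots}
An algorithm with discrete output that performs $\CO(1)$ root extractions in
total can be simulated under Assumption~\ref{ass:model} with a constant factor
of overhead.
\end{lemma}
\begin{proof}
Suppose that there are at most $c$ extractions. We remove the $c$-th one, and the
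claim follows by induction. Let it return the $i$-th root $\theta$ of $h$. From
then on, store every number as $p(\theta)/q(\theta)$, where $p$ and $q$ are real
polynomials of degree less than $\deg h$ and $q(\theta)\neq0$. Arithmetic is
performed on the fractions, reducing modulo $h$. The sign of $p(\theta)$ is a
first-order property of the coefficients of $p$ and $h$. By quantifier
elimination~\cite{BPR06}, it is determined by $\CO(1)$ arithmetic operations and
comparisons.
\end{proof}

We use one geometric subroutine, which works in this algebraic model.

\begin{theorem}[Callahan and Kosaraju~\cite{CK95}]\label{thm:knn}
Fix $D$ and $L$. Given $n$ points in Euclidean $\R^D$, the $L$ nearest neighbours
of all points, with ties broken arbitrarily, can be found deterministically in
time $\CO(n\log n)$.
\end{theorem}

\subsection{Partition Refinement}

A \emph{system} is a finite set $Q$ of states with finitely many transitions
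$p\xrightarrow{\ell}q$, where $\ell$ is a label, such that no two transitions
leaving the same state have the same label. It is thus a coalgebra for the
functor $\mathcal{P}_{\mathrm f}(\mathsf{Labels}\times(-))$. Its \emph{size} is
the number of states and transitions. \emph{Behavioural equivalence} $\sim$ is
the largest equivalence relation on $Q$ such that $p\sim p'$ and
$p\xrightarrow{\ell}q$ imply $p'\xrightarrow{\ell}q'$ for some $q'\sim q$.

\begin{proposition}\label{prop:refine}
For a system of size $s$ one can compute in time $\CO(s\log s)$ a numbering
$\nu\colon Q\to\N$ such that $\nu(p)=\nu(q)$ iff $p\sim q$. The numbering is
canonical, that is, it is preserved by every isomorphism between systems.
\end{proposition}
\begin{proof}
Sort the labels and replace them by their ranks $1,2,\dots$. As
in~\cite[Section~8]{WDMS20}, subdivide every transition by an intermediate state.
Colour that state by the rank of the label, and colour the original states $0$.
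A partition of the resulting digraph is \emph{stable} if it refines the colouring
and vertices of the same class have equally many out-neighbours in every class.

The restriction of a stable partition to $Q$ is contained in $\sim$. Conversely,
$\sim$ extends to a stable partition if we group transitions by their label and
the class of their target, because no label is repeated at a state. So the
coarsest stable partition restricts to $\sim$. Computing it in time
$\CO(s\log s)$ is the instance of~\cite[Section~7]{WDMS20} for the bag functor.
Berkholz, Bonsma and Grohe~\cite{BBG17} compute it in the same time together with
a numbering of its classes that is preserved by isomorphisms of coloured
digraphs.
\end{proof}

The class with the least number is called the \emph{first class} of the system.

\subsection{Matrix Algebras}

Fix $m\ge2$ and put $D=m^2$. Complex $m\times m$ matrices carry the inner product
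$\tr(y^*x)$, and the Hermitian ones form a Euclidean space $\Herm$ of dimension
$D$. The unitary group $\U(m)$ acts isometrically by $u\cdot x=uxu^*$. We extend
this action to tuples and sets. A matrix is \emph{scalar} if it is a multiple of
the identity.

By an \emph{algebra} we mean a complex subspace of matrices that contains the
identity and is closed under products and adjoints. Isomorphisms of algebras are
required to preserve adjoints. The centre of $\A$ is written $Z(\A)$. The
following facts are standard consequences of the decomposition of an algebra into
full matrix algebras; see~\cite[Chapter~III]{Dav96}.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $Z(\A)$ is spanned by its minimal projections. There are at most
$m$ of them, and every automorphism of $\A$ permutes them. Hence an element of
$Z(\A)$ has at most $m!$ images under automorphisms of $\A$.
\item\label{A2} If $Z(\A)$ consists of scalars, then every automorphism of $\A$
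is conjugation by a unitary element of $\A$.
\item\label{A3} Every trace-preserving isomorphism between two algebras is
conjugation by an element of $\U(m)$.
\end{enumerate}

For a set or tuple $f$ of Hermitian matrices, $\A(f)$ denotes the algebra that it
generates. If $f=(f_1,\dots,f_k)$ and $w=i_1\cdots i_r$ is a word over
$\{1,\dots,k\}$, we put $w(f)=f_{i_1}\cdots f_{i_r}$. The span of the words of
length at most $r$ grows strictly with $r$ until it equals $\A(f)$. Hence the
words of length less than $D$ span $\A(f)$. The \emph{type} $\tau(f)$ is the list
of the numbers $\tr w(f)$ for all words of length at most $2D$. The next lemma is
a form of the criterion of Specht and Pearcy~\cite{Spe40,Pea62}.

\begin{lemma}\label{lem:type}
Let $f,f'\in\Herm^k$. Then $\tau(f)=\tau(f')$ iff $u\cdot f=f'$ for some
$u\in\U(m)$. All such $u$ induce the same isomorphism
$\varphi_{f,f'}\colon\A(f)\to\A(f')$, namely $w(f)\mapsto w(f')$.
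\end{lemma}
\begin{proof}
Only the existence of $u$ needs an argument. The type determines all inner
products between words of length at most $D$. So if the types agree, the
assignment $w(f)\mapsto w(f')$ on these words extends to a linear isometry
$\varphi$ from $\A(f)$ onto $\A(f')$. The identity $\varphi(f_ia)=f_i'\varphi(a)$
holds when $a$ is a word of length less than $D$, and hence for all $a\in\A(f)$.
It follows that $\varphi(w(f))=w(f')$ for all words. Thus $\varphi$ preserves
products and adjoints. It preserves the trace on a spanning set, so \ref{A3}
applies.
\end{proof}

Writing $fg$ for the concatenation of two tuples, we obtain:

\begin{corollary}\label{cor:extend}
Let $f,f',g,g'\in\Herm^k$, with the entries of $g$ lying in $\A(f)$. If
$u\cdot f=f'$ and $\tau(fg)=\tau(f'g')$, then $u\cdot g=g'$.
\end{corollary}
\begin{proof}
Some unitary maps $fg$ to $f'g'$, and it agrees with $u$ on $\A(f)$.
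\end{proof}

\begin{theorem}[Jordan; see {\cite[\S36]{CR62}}]\label{thm:jordan}
For every $D$ there is an integer $J$ such that every finite subgroup of
$\mathrm{GL}_D(\C)$ has an abelian subgroup of index at most $J$.
\end{theorem}

\section{Congruence from a Unitary Point of View}\label{sec:abstract}

A unitary map between two real point sets preserves distances. So nothing is lost
by working in complex space. A \emph{configuration} is a finite set
$A\subseteq\C^d$ that spans $\C^d$ and in which every point carries a label.
Linear maps move labels along with points, and equality of configurations
includes equality of labels. For a group $G\le\U(d)$ we put
$\Sym_G(A)=\{g\in G: gA=A\}$. We process one configuration at a time and move it
into a standard position.

\begin{definition}\label{def:norm}
A \emph{$G$-normalization} assigns to every configuration $A$ a nonempty set
$\Phi(A)\subseteq G$ such that
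\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $\Phi(gA)=\Phi(A)g^{-1}$ for all $g\in G$, and
\item\label{N2} $uA$ is the same configuration for all $u\in\Phi(A)$.
\end{enumerate}
This configuration is the \emph{normal form} $A^\circ$.
\end{definition}

\begin{remark}\label{rem:coset}
Fix $v\in\Phi(B)$. If $gA=B$ with $g\in G$, then $vg\in\Phi(A)$ by \ref{N1}, so
$A^\circ=B^\circ$. Conversely, if $A^\circ=B^\circ$, then every element of
$v^{-1}\Phi(A)$ maps $A$ to $B$. So normal forms decide $G$-congruence, and when
they agree,
\[
  \{g\in G: gA=B\}=v^{-1}\Phi(A).
\]
\end{remark}

It is tempting to select an invariant family of bases from $A$, connect them by
transitions, and run partition refinement once. This cannot be efficient.

\begin{example}\label{ex:polygons}
Let $A$ consist of $k$ regular $q$-gons, centred at the origin, in mutually
orthogonal planes of $\R^{2k}$. The polygons can be rotated independently, and
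the symmetry group acts freely on ordered bases. So every nonempty invariant
family of ordered bases has at least $q^k=(n/k)^{d/2}$ members. Note, however,
that all these rotations are diagonal in a suitable complex basis.
\end{example}

We therefore look for such a basis first.

\begin{algorithm}[Informal]
Maintain a partition of the coordinates into blocks, initially a single block.
The maps still allowed are the block diagonal unitary ones.
\begin{enumerate}
\item Choose a block of size $m\ge2$. Represent the projections of the points to
this block by non-scalar Hermitian $m\times m$ matrices.
\item Halve this set of matrices equivariantly until its size is bounded.
\item Branch over the remaining matrices. In each branch, split the block into
the eigenspaces of the chosen matrix.
\item Repeat until all blocks have size one, and solve the problem for diagonal
maps.
\end{enumerate}
\end{algorithm}

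Step~(2) does not have to retain any information about $A$. It only proposes
coordinates, and the whole configuration is examined again in step~(4). We begin
with that step.

\section{Refinement on the Torus}\label{sec:torus}

We identify $\T^d$ with the group of diagonal unitary matrices. Vectors are
multiplied and divided coordinatewise.

\subsection{Points with the Same Support}

Let $1\le k\le d$, and let $P\subseteq(\C^\times)^k$ be a nonempty set of at most
$n$ labelled points. The group $\Lambda(P)=\{t\in\T^k:tP=P\}$ acts freely on $P$,
so it has at most $n$ elements.

Order $\C^\times$ by argument, breaking ties by modulus. For a finite nonempty
$V\subseteq\C^\times$ and any $z\in\C^\times$, let $\suc_V(z)$ be the least
element of $V$ above $z$, or the least element of $V$ if there is none above $z$.
This depends only on the induced cyclic order, which rotations preserve. Hence
\begin{equation}\label{eq:succ}
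  \suc_{tV}(tz)=t\,\suc_V(z)\qquad(t\in\T).
\end{equation}

\begin{construction}\label{con:torus}
For $a\in P$ and $1\le j\le k$, define $b=\nxt_j(a)$ as follows. Put $b_i=a_i$
for $i<j$. For $i=j,\dots,k$ in this order, put
\[
  b_i=\suc_{V_i}(a_i),\qquad\text{where }
  V_i=\{c_i: c\in P,\ c_1=b_1,\dots,c_{i-1}=b_{i-1}\}.
\]
By induction on $i$, every $V_i$ is nonempty, and $b\in P$. The \emph{successor
system} of $P$ has the state set $P$ and the transitions $a\to\nxt_j(a)$,
labelled by
\[
  \bigl(j,\ \text{the label of }a,\ |a_1|^2,\dots,|a_k|^2,\ \nxt_j(a)/a\bigr).
\]
\end{construction}

The system has size $\CO(n)$. After sorting $P$ lexicographically, each
transition is found by $\CO(k)$ binary searches. By~\eqref{eq:succ},
multiplication by $t\in\T^k$ is an isomorphism from the system of $P$ to the
system of $tP$.

\begin{lemma}\label{lem:torusbisim}
In the successor system, $a\sim b$ iff $b/a\in\Lambda(P)$.
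\end{lemma}
\begin{proof}
Elements of $\Lambda(P)$ are automorphisms of the system, which gives one
direction.

For the other, we first show that the system is strongly connected. We claim that
if $a,c\in P$ agree in all coordinates below $j$, then $c$ is reachable from $a$.
This is trivial for $j=k+1$, and we proceed by downward induction. Iterating
$\nxt_j$ keeps the coordinates below $j$ and moves the $j$-th coordinate
cyclically through $V_j$, which contains $c_j$. So we reach a point that agrees
with $c$ in all coordinates below $j+1$, and the induction hypothesis applies.

Now let $a\sim b$ and $t=b/a$. The transition labels record the moduli, so
$t\in\T^k$. Suppose that $c$ and $tc$ lie in $P$ and $c\sim tc$. Then both points
have the same label. Comparing their $j$-th transitions gives
$\nxt_j(c)\sim\nxt_j(tc)$ and $\nxt_j(tc)=t\,\nxt_j(c)$. Starting from $c=a$,
strong connectivity shows that $tP\subseteq P$, with labels preserved. As $P$ is
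finite, $tP=P$.
\end{proof}

\begin{corollary}\label{cor:orbit}
In time $\CO(n\log n)$ one can compute at most $k$ generators of $\Lambda(P)$ and
a $\Lambda(P)$-orbit $\Omega(P)\subseteq P$, such that $\Omega(tP)=t\,\Omega(P)$
for all $t\in\T^k$.
\end{corollary}
\begin{proof}
Let $\Omega(P)$ be the first class of the successor system. Dividing it by one of
its elements lists $\Lambda(P)$. For each $j$, consider the subgroup of elements
whose first $j-1$ coordinates are $1$. Its $j$-th coordinates form a finite
cyclic subgroup of $\T$. If that group is nontrivial, it is generated by its
member of least positive argument, and we pick an element with this $j$-th
coordinate. The chosen elements generate $\Lambda(P)$.
\end{proof}

\subsection{Combining Different Supports}

The groups belonging to different supports may share coordinates. They are
reconciled by a small integer computation. Call $z\in(\C^\times)^h$ \emph{least}
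in a set if $(\arg z_1,\dots,\arg z_h)$ is lexicographically least.

\begin{lemma}\label{lem:lattice}
Let $h$ and $k$ be bounded. Suppose we are given an integer $N\le n^{\CO(1)}$,
elements $\lambda_1,\dots,\lambda_k\in\T^h$ with $\lambda_i^N=1$, and
$z\in(\C^\times)^h$. Write $\lambda^e=\prod_i\lambda_i^{e_i}$ for $e\in\Z^k$. In
time $(\log n)^{\CO(1)}$ one can compute an $e$ for which $z\lambda^e$ is least,
and $\CO(1)$ generators of $\{e\in\Z^k:\lambda^e=1\}$.
\end{lemma}
\begin{proof}
For $x\in\C^\times$ put $\ind(x)=\lfloor N\arg(x)/2\pi\rfloor$. This integer can
be computed without rounding. Define $c_p$ by $p\arg x=\arg(x^p)+2\pi c_p$. Then
$c_1=0$ and $c_N=\ind(x)$. Moreover, $c_{p+q}=c_p+c_q+1$ if
$\arg(x^{p+q})<\arg(x^p)$, and $c_{p+q}=c_p+c_q$ otherwise. So binary powering
finds $c_N$ in $\CO(\log N)$ steps.

Multiplying $x$ by an $N$-th root of unity $\zeta$ adds $\ind(\zeta)$ to
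$\ind(x)$ modulo $N$, and leaves the fractional part of $N\arg(x)/2\pi$
unchanged. Apply $\ind$ coordinatewise, and let $M$ be the integer matrix whose
columns are the vectors $\ind(\lambda_i)$, followed by $N$ times the unit
vectors. We have to find the lexicographically least nonnegative vector in
$\ind(z)+M\Z^{k+h}$, and the integer kernel of $M$.

Compute a unimodular $W$ such that $MW=(H\mid0)$, with $H$ lower triangular and
positive on the diagonal. This takes time polynomial in $\log N$~\cite{KB79}. The
least vector is obtained by reducing the coordinates of $\ind(z)$ one after
another by the columns of $H$, and $W$ converts the multipliers into $e$. The last
$k$ columns of $W$ generate the kernel of $M$, and their first $k$ entries give
the required generators.
\end{proof}

\begin{proposition}\label{prop:torus}
There is a $\T^d$-normalization $\Phi$ such that one element $t\in\Phi(A)$ and
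$\CO(1)$ generators of $\Lambda=\Sym_{\T^d}(A)$ can be computed in time
$\CO(n\log n)$, with $\CO(1)$ root extractions. We have $\Phi(A)=\Lambda t$. The
algorithm also finds an $N\le n^{2^d}$ such that $\lambda^N=1$ for all
$\lambda\in\Lambda$.
\end{proposition}
\begin{proof}
The \emph{support} of a point is the set of its nonzero coordinates. Let $S$
range over the nonempty supports that occur in $A$, and regard the set $A_S$ of
points with support $S$ as a subset of $(\C^\times)^S$. Apply
Corollary~\ref{cor:orbit} to each $A_S$ and put
\[
  \Omega=\prod_S\Omega(A_S),\qquad \Pi=\prod_S\Lambda(A_S),\qquad N=|\Pi|.
\]
These products are not listed. The group $\Pi$ acts simply transitively on
$\Omega$, and we know $\CO(1)$ generators for it.

Since $A$ spans $\C^d$, every coordinate $j$ lies in some support. Let $S(j)$ be
the first such support in a fixed order of the subsets of $\{1,\dots,d\}$. For
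$o=(o_{S,j})\in\prod_S(\C^\times)^S$ define
\[
  r(o)=\Bigl(\frac{o_{S,j}}{o_{S(j),j}}\Bigr)_{S,\ j\in S},
  \qquad
  t(o)=\Bigl(\frac{|o_{S(j),j}|}{o_{S(j),j}}\Bigr)_{1\le j\le d}\in\T^d .
\]
Let $\Phi(A)$ consist of the $t(o)$ for those $o\in\Omega$ that make $r(o)$
least. Replacing $A$ by $sA$, for $s\in\T^d$, replaces $\Omega$ by $s\Omega$. Since
$r(so)=r(o)$ and $t(so)=t(o)s^{-1}$, condition \ref{N1} holds.

The map $r$ is multiplicative. An element of $\Pi$ lies in its kernel iff its
components are the restrictions of a single $s\in\T^d$. Moreover, $s\in\Lambda$
iff $s|_S\in\Lambda(A_S)$ for all $S$. So the kernel of $r$ on $\Pi$ is
identified with $\Lambda$. The moduli of the entries of $r(o)$ are the same for
all $o\in\Omega$. Therefore all minimizers have the same value of $r$, and they
form one $\Lambda$-orbit. Hence $\Phi(A)$ is a coset of $\Lambda$, which gives
\ref{N2}.

Finally, choose any $o\in\Omega$ and apply Lemma~\ref{lem:lattice} to $z=r(o)$
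and the images under $r$ of the generators of $\Pi$. Reducing the exponents modulo
$N$ and powering yields a minimizer and generators of $\Lambda$. Evaluating
$t$ at the minimizer takes $d$ square roots.
\end{proof}

\section{Refinement on Sets of Matrices}\label{sec:halving}

We turn to the search for coordinates. Fix $m$ with $2\le m\le d$. Let $D=m^2$,
let $J$ be given by Theorem~\ref{thm:jordan}, and put
\[
  K=2\cdot m!\cdot J .
\]

\begin{assumption}
Throughout this section, $X\subseteq\Herm$ is a set of $n\ge K$ non-scalar
matrices.
\end{assumption}

Our aim is to compute a nonempty set of at most $n/2$ non-scalar Hermitian
matrices in a way that commutes with the action of $\U(m)$. One way to achieve
this is \emph{pruning}: given an invariant colouring of $X$ by labels that uses
at least two colours, keep a smallest colour class, breaking ties in favour of
the least colour. We show that when pruning is not available, $X$ has so much
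symmetry that another way opens.

\subsection{Local Frames}

Let $\rho>0$ be the least radius such that some closed ball of radius $\rho$,
centred at a point of $X$, contains at least $K$ points of $X$. The
\emph{proximity graph} joins two points of $X$ if their distance is at most
$\rho$. We write $C(x)$ for the vertex set of the component of $x$, and $B_r(x)$
for the set of points that are at most $r$ edges away from $x$.

\begin{lemma}\label{lem:graph}
The proximity graph has a component with at least $K$ points. Its degrees are
less than $3^DK$, and it can be computed in time $\CO(n\log n)$.
\end{lemma}
\begin{proof}
The first claim holds by the definition of $\rho$. Choose a maximal subset of
$B_1(x)$ with pairwise distances at least $\rho$. The open balls of radius
$\rho/2$ around its points are disjoint and lie in a ball of radius $3\rho/2$, so
it has at most $3^D$ points. Every point of $B_1(x)$ has distance less than
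$\rho$ from one of them. By the minimality of $\rho$, each of them accounts in
this way for fewer than $K$ points. Hence $|B_1(x)|<3^DK$. Both $\rho^2$ and the
edges can therefore be read off the lists computed by Theorem~\ref{thm:knn} for
$L=\min(3^DK,n-1)$.
\end{proof}

The \emph{profile} of $x$ is the sequence $(\dim\A(B_r(x)))_{0\le r\le D}$. Given
the graph, it can be computed in constant time.

\begin{lemma}\label{lem:profile}
If all points have the same profile, then $\A(B_D(x))=\A(C(x))$ for all $x\in X$.
\end{lemma}
\begin{proof}
The profile is a nondecreasing sequence of $D+1$ integers between $1$ and $D$. So
there is an $r<D$ such that $\A(B_r(x))=\A(B_{r+1}(x))$ for all $x$. If $x$ and
$y$ are adjacent, then
\[
  \A(B_r(y))\subseteq\A(B_{r+1}(x))=\A(B_r(x)),
\]
and by symmetry equality holds. Thus $\A(B_r(x))$ is constant on $C(x)$, and it
contains every point of $C(x)$.
\end{proof}

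For the rest of this subsection and the next, suppose that all profiles agree.
A bounded neighbourhood then supplies coordinates for its whole component.

\begin{construction}\label{con:frames}
A \emph{frame at $x$} is a tuple $f\in B_D(x)^D$ such that $f_1=x$ and
$\A(f)=\A(C(x))$. We write $C(f)=C(f_1)$. The \emph{frame system} has the frames
as its states, and it has a transition
\[
  f\xrightarrow{\ \tau(fg)\ }g\qquad\text{whenever } g_1\in B_1(f_1).
\]
\end{construction}

There is a frame at every $x$. Indeed, starting from $(x)$ we may append points of
$B_D(x)$ that increase the dimension of the generated algebra, and then pad the
tuple by repetition. Consequently, any two frames of the same component are
reachable from each other. By Corollary~\ref{cor:extend}, applied with $f'=f$ and
the identity matrix, distinct frames $g$ of the component of $f$ have distinct
types $\tau(fg)$. In particular no label is repeated at a state. By
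Lemmas~\ref{lem:graph} and~\ref{lem:profile}, the system has size $\CO(n)$ and is
obtained from the graph in time $\CO(n)$.

\begin{lemma}\label{lem:framebisim}
Two frames satisfy $f\sim f'$ iff there is a $u\in\U(m)$ with $u\cdot f=f'$ and
$u\cdot C(f)=C(f')$.
\end{lemma}
\begin{proof}
Such a $u$ preserves distances, so it is a graph isomorphism between the two
components. It maps frames to frames and preserves types. It is therefore an
isomorphism between the parts of the system reachable from $f$ and from $f'$, and
$f\sim f'$.

Conversely, let $f\sim f'$. The transition from $f$ to itself is matched by a
transition $f'\to g'$ with $\tau(ff)=\tau(f'g')$. Hence $\tau(f)=\tau(f')$, and
Lemma~\ref{lem:type} provides a unitary $u$ with $u\cdot f=f'$. We claim that for
every frame $g$ of $C(f)$, the tuple $u\cdot g$ is a frame of $C(f')$ and
$g\sim u\cdot g$. This holds for $g=f$. Suppose that it holds for $g$, and let
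$g\to h$ be a transition. It is matched by a transition $u\cdot g\to h'$ with the
same label and with $h\sim h'$. The entries of $h$ lie in $\A(C(f))=\A(g)$, so
$u\cdot h=h'$ by Corollary~\ref{cor:extend}. The claim follows by reachability.
Taking first entries gives $u\cdot C(f)\subseteq C(f')$. The same argument for
$u^{-1}$ gives the reverse inclusion.
\end{proof}

\subsection{Short Orbits}

Let $F$ be the first class of the frame system. In this subsection we suppose
that $F$ contains a frame at every point of $X$. By Lemma~\ref{lem:framebisim},
all components then have the same size. By Lemma~\ref{lem:graph} this size is at
least $K$, so there are at most $n/K$ components.

Fix $f\in F$, and put $C=C(f)$ and $\A=\A(f)$. Consider
\[
  \Gamma=\{\varphi_{f,g}: g\in F,\ C(g)=C\}.
\]
By Lemma~\ref{lem:framebisim}, $\Gamma$ consists precisely of the automorphisms
of $\A$ induced by unitaries $u$ with $u\cdot C=C$. It is therefore a finite
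group. Distinct frames $g$ give distinct automorphisms, so
$|\Gamma|\ge|C|\ge K\ge J+1$.

\begin{lemma}\label{lem:short}
Let $\gamma_0,\dots,\gamma_J\in\Gamma$ be distinct, and define the algebras
\[
  \B_{ij}=\{a\in\A:\gamma_i(a)=\gamma_j(a)\}\qquad(0\le i,j\le J).
\]
For some $i$ and $j$, the centre $Z(\B_{ij})$ contains a non-scalar matrix, and
every element of $Z(\B_{ij})$ has at most $K/2$ images under $\Gamma$.
\end{lemma}
\begin{proof}
If $Z(\A)$ contains a non-scalar matrix, take $i=j$. Then $\B_{ij}=\A$, and the
claim follows from \ref{A1}.

Suppose that $Z(\A)$ consists of scalars. The group $\Gamma$ acts faithfully and
linearly on $\A$, which has dimension at most $D$. By Theorem~\ref{thm:jordan} it
has an abelian subgroup $\Delta$ of index at most $J$. Two of the $J+1$ given
elements lie in the same left coset, so $\delta=\gamma_i^{-1}\gamma_j$ belongs to
$\Delta\setminus\{1\}$ for some $i\ne j$. The algebra $\B_{ij}$ is the set of
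fixed points of $\delta$.

By \ref{A2}, $\delta$ is conjugation by a unitary $v\in\A$, and $v$ is non-scalar
since $\delta\neq1$. Now $\B_{ij}$ consists of the elements of $\A$ that commute
with $v$. Hence $v\in Z(\B_{ij})$.

Every element of $\Delta$ commutes with $\delta$ and therefore restricts to an
automorphism of $\B_{ij}$. By \ref{A1}, an element of $Z(\B_{ij})$ has at most
$m!$ images under $\Delta$. It thus has at most $J\cdot m!=K/2$ images under
$\Gamma$.
\end{proof}

\begin{lemma}\label{lem:spread}
If $y\in\A$ has at most $K/2$ images under $\Gamma$, then the set
$\{\varphi_{f,g}(y):g\in F\}$ has at most $n/2$ elements.
\end{lemma}
\begin{proof}
Let $g,g'\in F$ belong to the same component. By Lemma~\ref{lem:framebisim}, both
$\varphi_{f,g}$ and $\varphi_{f,g'}$ are induced by unitaries that map $C$ onto
this component. So $\varphi_{f,g'}\in\varphi_{f,g}\Gamma$. Each of the at most
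$n/K$ components therefore contributes at most $K/2$ matrices.
\end{proof}

\begin{example}
Let $m=2$, and let $X$ consist of the matrices $aa^*$ for the vertices $a$ of a
large regular polygon centred at the origin of $\R^2$. The proximity graph is
connected, $\A$ is the full matrix algebra, and $\Gamma$ is dihedral. The fixed
algebra of a small rotation in $\Gamma$ is spanned by the identity and
\[
  y=\begin{pmatrix}0&-\mathrm i\\ \mathrm i&0\end{pmatrix}.
\]
The orbit of $y$ is $\{y,-y\}$, and the eigenvectors of $y$ diagonalize the
rotations of the polygon. No non-scalar real symmetric matrix has a bounded orbit
here, which is why we work over $\C$.
\end{example}

\subsection{The Halving Step}

\begin{algorithm}[\textsc{Halve}$(X)$]\label{alg:halve}
\leavevmode
\begin{enumerate}
\item Compute the proximity graph and the profiles. If two profiles differ, prune
by profile and return the result.
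\item Build the frame system and apply Proposition~\ref{prop:refine}. Colour each
point by the least number of a frame at that point. If two colours differ, prune
and return the result.
\item\label{step:choose} Now the first class $F$ has a frame at every point.
Choose any $f\in F$. Among the $g\in F$ with $C(g)=C(f)$, let $g_0,\dots,g_J$ be
those with the least types $\tau(fg)$, in increasing order. Put
$\gamma_i=\varphi_{f,g_i}$.
\item\label{step:y} For all $0\le i,j\le J$, compute the orthogonal projection
$\pi_{ij}$ onto $Z(\B_{ij})$. List the matrices
\[
  z+z^*\quad\text{and}\quad \mathrm i\,(z-z^*),\qquad z=\pi_{ij}(w(f)),
\]
for the words $w$ of length less than $D$, in a fixed order. If the list contains
a non-scalar matrix, let $y_{ij}$ be the first one and put
$Y_{ij}=\{\varphi_{f,g}(y_{ij}):g\in F\}$.
\item Return $Y_{ij}$ for the lexicographically first pair $(i,j)$ such that
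$Y_{ij}$ is defined and has at most $n/2$ elements.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:halve}
Algorithm~\ref{alg:halve} runs in time $\CO(n\log n)$, without root extractions.
It returns a nonempty set of at most $n/2$ non-scalar Hermitian matrices, and
\[
  \textsc{Halve}(u\cdot X)=u\cdot\textsc{Halve}(X)\qquad(u\in\U(m)).
\]
\end{theorem}
\begin{proof}
\emph{Output.} The claim is clear if the algorithm prunes. Otherwise, take the
pair $(i,j)$ given by Lemma~\ref{lem:short}. The matrices listed in
step~\ref{step:y} are Hermitian and span $Z(\B_{ij})$, because the words span
$\A$ and the centre is closed under adjoints. So $y_{ij}$ is defined, and
$|Y_{ij}|\le n/2$ by Lemma~\ref{lem:spread}. Thus some set is returned. It is
nonempty and consists of unitary conjugates of a non-scalar Hermitian matrix.

\emph{Independence of $f$.} Suppose that $f'\in F$ is chosen in
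step~\ref{step:choose}. By Lemma~\ref{lem:framebisim}, some unitary $u$ maps $f$
to $f'$ and $C(f)$ onto $C(f')$. By the same lemma it maps the frames of $F$ in
$C(f)$ onto those in $C(f')$. It preserves types, and there are no ties among the
types $\tau(fg)$. So the frames selected for $f'$ are the $u\cdot g_i$. The
algebras $\B_{ij}$, their centres and the lists of step~\ref{step:y} are then
conjugated by $u$. In particular, $y_{ij}$ is replaced by
$u\cdot y_{ij}=\varphi_{f,f'}(y_{ij})$. Since
$\varphi_{f',g}\circ\varphi_{f,f'}=\varphi_{f,g}$, the sets $Y_{ij}$ are
unchanged.

\emph{Equivariance.} A unitary $u$ is an isomorphism between the proximity graphs
of $X$ and $u\cdot X$. It preserves profiles and induces an isomorphism of the
frame systems, so it preserves the canonical numbering. Hence both pruning steps
commute with $u$. In the remaining case we may choose $u\cdot f$ in the run on
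$u\cdot X$, and then every $Y_{ij}$ is conjugated by $u$.

\emph{Time.} The first two steps take time $\CO(n\log n)$ by
Lemma~\ref{lem:graph} and Proposition~\ref{prop:refine}.
Step~\ref{step:choose} sorts $\CO(n)$ labels. Each $y_{ij}$, and each value
$\varphi_{f,g}(y_{ij})$, is found by linear algebra in bounded dimension. There
are boundedly many sets $Y_{ij}$, and duplicates in each of them are removed by
sorting.
\end{proof}

\section{Efficient Congruence Testing}\label{sec:main}

\subsection{The Algorithm}

Let $\beta$ be a partition of $\{1,\dots,d\}$ into intervals, called
\emph{blocks}, and let $G_\beta$ be the group of block diagonal unitary matrices.
For a block $I$, we write $a_I$ for the corresponding part of a vector $a$, and
$g_I$ for the corresponding block of $g\in G_\beta$.

\begin{algorithm}\label{alg:main}
Given $\beta$ and a configuration $A$, compute $\Phi_\beta(A)$ as follows.
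\begin{enumerate}
\item If all blocks are singletons, use Proposition~\ref{prop:torus}.
\item Otherwise let $I$ be the first block of size $m\ge2$, and put
$X=\{a_Ia_I^*: a\in A,\ a_I\neq0\}$.
\item While $|X|\ge K$, replace $X$ by $\textsc{Halve}(X)$. Here $K$ is the
constant belonging to $m$. Call the final set $Y$.
\item\label{step:diag} For each $y\in Y$, choose $u_y\in G_\beta$ such that
$(u_y)_I\cdot y$ is diagonal with nondecreasing entries. Obtain $\beta_y$ from
$\beta$ by splitting $I$ into the maximal intervals on which these entries are
constant. Compute $\Phi_{\beta_y}(u_yA)$ recursively.
\item\label{step:union} Return the union of the sets $\Phi_{\beta_y}(u_yA)\,u_y$
over those $y\in Y$ whose recursive call produced the least normal form.
\end{enumerate}
\end{algorithm}

The initial set $X$ is nonempty because $A$ spans $\C^d$. Its elements have rank
one and hence are non-scalar. So $Y$ is a nonempty set of non-scalar matrices, and
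every $\beta_y$ has more blocks than $\beta$. The recursion has depth less than
$d$.

\subsection{Correctness}

\begin{proposition}\label{prop:correct}
$\Phi_\beta$ is a $G_\beta$-normalization.
\end{proposition}
\begin{proof}
We use downward induction on the number of blocks. The base case is
Proposition~\ref{prop:torus}.

If $u_y$ and $u_y'$ are two choices in step~\ref{step:diag}, then both produce the
same diagonal matrix. The $I$-block of $h=u'_yu_y^{-1}$ commutes with that matrix,
so $h\in G_{\beta_y}$. By \ref{N1} for $\beta_y$,
\[
  \Phi_{\beta_y}(u_y'A)\,u_y'=\Phi_{\beta_y}(u_yA)\,h^{-1}hu_y
  =\Phi_{\beta_y}(u_yA)\,u_y .
\]
Thus the output does not depend on the choices.

Now replace $A$ by $gA$, where $g\in G_\beta$. The initial set $X$ becomes
$g_I\cdot X$, and by Theorem~\ref{thm:halve} the set $Y$ becomes $g_I\cdot Y$. For
the matrix $g_I\cdot y$ we may choose $u_yg^{-1}$ in step~\ref{step:diag}. The
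recursive calls then have the same arguments as before, and the output is
multiplied by $g^{-1}$ on the right. This is \ref{N1}. Condition \ref{N2} is
enforced by step~\ref{step:union}.
\end{proof}

\subsection{Efficiency}

\begin{proposition}\label{prop:time}
For $|A|=n$, Algorithm~\ref{alg:main} takes time $\CO(n\log n)$ and $\CO(1)$ root
extractions. It returns the normal form $A^\circ$ and a representation
\[
  \Phi_\beta(A)=\Lambda u_1\cup\dots\cup\Lambda u_c,\qquad c=\CO(1),
\]
where $\Lambda=\Sym_{\T^d}(A^\circ)$ is given by $\CO(1)$ generators and an
integer $N\le n^{2^d}$ with $\lambda^N=1$ for all $\lambda\in\Lambda$.
\end{proposition}
\begin{proof}
The recursion tree has bounded depth and bounded degree, so it has $\CO(1)$
nodes. Proposition~\ref{prop:torus} covers the leaves. At an inner node, the calls
of \textsc{Halve} take total time
\[
  \sum_{i\ge0}\CO\bigl(2^{-i}n\log n\bigr)=\CO(n\log n).
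\]
Diagonalizing a Hermitian matrix takes $\CO(1)$ operations and root extractions.
Normal forms are compared after sorting.

At a leaf, the representation is that of Proposition~\ref{prop:torus}; note that
$A$ and $A^\circ$ have the same diagonal symmetries there, since $\T^d$ is
abelian. All branches retained in step~\ref{step:union} have the same normal form
and hence the same $\Lambda$. So their union is again of the stated form.
\end{proof}

We return to real point sets. A \emph{congruence} between two labelled sets in
$\R^d$ is a label-preserving bijection induced by an isometry of $\R^d$.

\begin{theorem}\label{thm:main}
For every fixed $d$ there is a deterministic algorithm that, given a set $A$ of
$n$ labelled points in $\R^d$, computes in time $\CO(n\log n)$
\begin{enumerate}
\item an ordering $a_1,\dots,a_n$ of $A$ such that, whenever $A$ and $B$ are
congruent, $a_i\mapsto b_i$ is a congruence, and
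\item $\CO(1)$ permutations that generate the group of congruences from $A$ to
itself.
\end{enumerate}
In particular, congruence of two sets of $n$ points in $\R^d$ can be decided in
time $\CO(n\log n)$. Only arithmetic operations and comparisons are applied to
real numbers.
\end{theorem}
\begin{proof}
We may assume $n\ge2$. Translate the centroid of $A$ to the origin and express the
points in an orthonormal basis of their span. This gives a spanning set
$A'\subseteq\R^e$ with $1\le e\le d$, which we regard as a configuration in
$\C^e$. Run Algorithm~\ref{alg:main} in dimension $e$ with a single block. Sort
the normal form $u_1A'$, and order $A$ accordingly.

If $A$ and $B$ are congruent, then $B'=hA'$ for an orthogonal matrix $h$, so the
normal forms agree. The map $a_i'\mapsto b_i'$ is then the restriction of a
unitary map. It preserves labels and distances, so $a_i\mapsto b_i$ is a
congruence.

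A unitary symmetry of $A'$ maps a real basis to real vectors and is therefore
orthogonal. So the congruences of $A$ with itself correspond to the elements of
$\Sym_{\U(e)}(A')$. By Remark~\ref{rem:coset}, this group equals
$u_1^{-1}(\Lambda u_1\cup\dots\cup\Lambda u_c)$. It is generated by the elements
$u_1^{-1}u_j$ together with the elements $u_1^{-1}\lambda u_1$ for the generators
$\lambda$ of $\Lambda$. Each of them is turned into a permutation by sorting.

To decide congruence, centre and order both sets, and choose a basis of the span
of $A$ among the $a_i$. Check that corresponding labels agree, that the
corresponding points of $B$ have the same Gram matrix as this basis, and that
every $b_i$ is the same linear combination of these points as $a_i$ is of the
basis. This tests in time $\CO(n)$ whether $a_i\mapsto b_i$ is a congruence.

The whole computation uses $\CO(1)$ root extractions, and Lemma~\ref{lem:roots}
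removes them.
\end{proof}

\section{Other Groups and Other Objects}\label{sec:other}

Proposition~\ref{prop:time} describes all congruences between two sets at once.
This allows us to search among them for one that lies in a prescribed group.
Recall that a closed subgroup of $\Orth(d)$ is a real algebraic set. We regard the
coefficients of its defining equations as constants of the program.

\begin{theorem}\label{thm:group}
Fix a closed subgroup $G\le\Orth(d)$. Given two sets $A,B$ of $n$ labelled points
in $\R^d$, one can decide in time $\CO(n\log n)$ whether $gA=B$ for some $g\in G$.
\end{theorem}
\begin{proof}
We may assume that the linear spans of $A$ and $B$ have the same dimension
$e\ge1$. Let the columns of the $d\times e$ matrices $E_A$ and $E_B$ be
orthonormal bases of these spans. Normalize $A'=E_A^*A$ and $B'=E_B^*B$ under
$\U(e)$, and reject if the normal forms differ. Otherwise fix $v\in\Phi(B')$. By
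Remark~\ref{rem:coset} and Proposition~\ref{prop:time}, we have $gA=B$ iff
\[
  gE_A=E_Bv^{-1}\lambda u_i\qquad\text{for some $i\le c$ and $\lambda\in\Lambda$.}
\]
We treat each $i$ separately. Put $Q=E_Au_i^{-1}$ and $P=E_Bv^{-1}$, and define
\[
  \Sigma=\{t\in\T^e:\exists g\in G\ \ gQ=Pt\},\qquad
  H_Q=\{t\in\T^e:\exists g\in G\ \ gQ=Qt\}.
\]
The task is to decide whether $\Lambda$ meets $\Sigma$. The set $\Sigma$ is
defined by a fixed first-order formula in the entries of $P$ and $Q$. So we can
test whether it is empty, and otherwise find some $t_0\in\Sigma$, with $\CO(1)$
operations and root extractions~\cite{BPR06}. If $g_0Q=Pt_0$, then $gQ=Pt$ is
equivalent to $g_0^{-1}gQ=Qt_0^{-1}t$. Hence $\Sigma=t_0H_Q$.

Since $G$ is a compact group, $H_Q$ is a closed subgroup of $\T^e$. It is
therefore the common kernel of finitely many characters
$t\mapsto t_1^{k_1}\cdots t_e^{k_e}$. We claim that only finitely many groups
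occur as $Q$ ranges over all complex $d\times e$ matrices. The equivalence
relation $H_Q=H_{Q'}$ is semialgebraic, so by definable choice it has a
semialgebraic set of representatives~\cite[Chapter~6]{vdD98}. This set is
countable, because $\T^e$ has only countably many closed subgroups. A countable
semialgebraic set is finite, which proves the claim.

We store defining characters for each of these finitely many groups in the
program. Quantifier elimination identifies $H_Q$ among them in constant time. Let
$\chi\colon\T^e\to\T^h$ be the tuple of its characters. Then $\Lambda$ meets
$\Sigma$ iff the least element of $\chi(t_0)^{-1}\chi(\Lambda)$ is $(1,\dots,1)$,
and Lemma~\ref{lem:lattice} decides this. Finally we apply
Lemma~\ref{lem:roots}.
\end{proof}

\begin{example}
Each of the following problems can be solved in time $\CO(n\log n)$ for every
fixed $d$.
\begin{enumerate}
\item \emph{Congruence without reflections.} Centre both sets and take
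$G=\mathrm{SO}(d)$.

\item \emph{Congruence of two arrangements of $n$ linear subspaces.} Represent a
subspace by its orthogonal projection matrix, a point of $\R^{d\times d}$, and let
$G\le\Orth(d^2)$ be the group of conjugations by orthogonal matrices. Sets of
tensors of bounded order are handled in the same way.

\item \emph{Similarity and affine equivalence.} Centre both sets and pass to their
spans. For similarity, rescale so that $\sum_a\|a\|^2=1$. For affine equivalence,
choose a matrix $M_A$ with $M_A(\sum_a aa^{\mathsf T})M_A^{\mathsf T}=1$, and
likewise $M_B$. If $gA=B$ for a linear map $g$, then $h=M_BgM_A^{-1}$ satisfies
$hh^{\mathsf T}=1$. So $A$ and $B$ are affinely equivalent iff $M_AA$ and $M_BB$
are congruent.

\item \emph{Congruence of geometric graphs} with $n$ vertices and edges in total.
Centre the vertex set $A$, where $|A|\ge2$. Let $\mu$ be its least distance, let
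$R$ be its largest norm, and put $\varepsilon=\mu^2/(8R^2)$. Since $\mu\le2R$, we
have $2R\varepsilon<\mu$, so $(a,b)\mapsto a+\varepsilon b$ is injective on
$A\times A$. Add the point $a+\varepsilon b$ for every ordered pair of adjacent
vertices, and label each point by whether it is a vertex and whether it encodes an
edge. An orthogonal map is an isomorphism between two geometric graphs iff it
matches the resulting labelled sets. Now take $G=\Orth(d)$.
\end{enumerate}
\end{example}

\section{Conclusions and Further Work}

We have shown that congruence of $n$-point sets has complexity $\Theta(n\log n)$
in every fixed dimension, and that canonical orderings and symmetry groups can be
computed within the same upper bound. Partition refinement enters twice. On the
successor system it solves the problem for diagonal maps. On the frame system it
either finds a smaller class or certifies enough symmetry for Jordan's theorem to
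apply. Both outcomes are again sets of Hermitian matrices of the same format, so
the step can be repeated without increasing the ambient dimension.

The result concerns the dependence on $n$ in the model of exact real arithmetic.
The constants grow very quickly with $d$, and we have not tried to make them
practical. It would be interesting to know whether time
$2^{\CO(d\log d)}\,n\log n$ is possible. We also make no claim about bit
complexity, since repeated halving and the powering in Lemma~\ref{lem:lattice}
can produce long numbers. A near-linear bound on the number of bit operations for
rational inputs is a natural next goal. Finally, our arguments rely on exact
equality of types, and they do not apply to congruence up to a given error.

\end{document}
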